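\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PM}{\mathcal{P}^1\mathcal{M}_g}
\newcommand{\PT}{\mathcal{P}^1\mathcal{T}_g}
\newcommand{\QM}{\mathcal{Q}^1\mathcal{M}_g}
\newcommand{\QT}{\mathcal{Q}^1\mathcal{T}_g}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\|#1\right\|}
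\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Polynomial mixing for the earthquake flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Thurston's earthquake flow over the moduli space of closed
hyperbolic surfaces. We prove that it mixes H\"older observables at a
polynomial rate, for Mirzakhani's invariant measure and, more generally, for
every measure coming from an ergodic $\SL(2,\R)$-invariant measure on quadratic
differentials. For Lipschitz observables, the exponent is the one that the
spectral gap gives for the Teichm\"uller horocycle flow. It also follows that
Thurston's stretch flow is exponentially mixing.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$, and let $\MM_g$ be the
moduli space of hyperbolic metrics on $S$. A measured geodesic lamination
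$\lambda$ on a hyperbolic surface $X$ determines a family of deformations
$E_{t\lambda}X$, the earthquakes, obtained by shearing $X$ along the leaves of
$\lambda$. When $\lambda$ is a simple closed geodesic, these are the
Fenchel--Nielsen twists. The length of $\lambda$ does not change during the
deformation. Hence $E_t(X,\lambda)=(E_{t\lambda}X,\lambda)$ is a flow, the
\emph{earthquake flow}, on the bundle $\PM\to\MM_g$ of measured laminations of
length one.

The Weil--Petersson volume and Thurston's measure on laminations combine into an
invariant probability measure $\nu$ on $\PM$. Mirzakhani \cite{Mi1} discovered
that the resulting system is measurably isomorphic to the Teichm\"uller
horocycle flow on the moduli space $\QM$ of unit area quadratic differentials,
endowed with the Masur--Veech measure. In particular, for $f_1,f_2\in L^2(\nu)$,
\begin{equation}\label{mix}
C_t(f_1,f_2):=\int f_1\cdot f_2\circ E_t\dd\nu-\int f_1\dd\nu\int f_2\dd\nu
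\longrightarrow0\qquad(t\to\infty).
\end{equation}
Calderon and Farre \cite{CF1} extended the isomorphism to a Borel bijection
between $\PM$ and $\QM$. Every ergodic $\SL(2,\R)$-invariant probability measure
on $\QM$ thus yields a measure $\nu$ on $\PM$ satisfying \eqref{mix}. We call
these measures \emph{affine}. Our purpose is to give a rate in \eqref{mix}.

\begin{mainthm}
The earthquake flow is polynomially mixing for H\"older observables, with
respect to Mirzakhani's measure and to every other affine measure. For Lipschitz
observables, $C_t(f_1,f_2)=O(t^{-\kappa}(\log t)^5)$, where $\kappa\in(0,1]$ is
the exponent of the spectral gap of the corresponding $\SL(2,\R)$ action.
\end{mainthm}

The exponent $\kappa$ and the norms are defined in Section \ref{sec:statements},
and Theorem \ref{thm:decay} is the precise statement.

For flat surfaces, rates of mixing are well understood. Avila, Gou\"ezel and
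Yoccoz \cite{AGY} proved exponential mixing of the Teichm\"uller flow on strata
of Abelian differentials, and deduced from it a spectral gap for the $\SL(2,\R)$
action. This was extended to quadratic differentials by Avila and Resende
\cite{AR}, and to algebraic measures by Avila and Gou\"ezel \cite{AG}. By the
work of Ratner \cite{Rt}, correlations of smooth observables under the horocycle
flow are then $O(t^{-\kappa})$, up to a logarithm.

These results do not apply directly to earthquakes, because Mirzakhani's
isomorphism is discontinuous and does not respect any of the usual classes of
regular observables. Arana-Herrera and Wright \cite{AW} showed that the two flows
are not conjugate by any orbifold map, and that the earthquake flow has no
continuous renormalization. Whether it mixes polynomially is a question left open
there and in the work of Bonnafoux \cite{Bf}, who proved that, for a class of
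Lipschitz observables, the rate cannot be faster than polynomial. The closest
positive result is due to Calderon and Farre \cite{CF2}. They established
continuity properties of the isomorphism which allow one to transfer
equidistribution statements, without rates. To our knowledge, no upper bound on
the correlations \eqref{mix} was known.

Our plan comes from \cite{AGY}. In that paper, mixing is established in a model
which is only measurably isomorphic to the flow. Observables are carried to the
model by discarding a set of controlled measure on which the isomorphism behaves
badly \cite[\S4.4]{AGY}. It is also pointed out there that, once a spectral gap
is known, regularity is only needed along the orbits of $\SO(2,\R)$
\cite[Appendix B]{AGY}. We take the flat surfaces as our model, and the proof has
two parts.

The first part is geometric. We shear a flat surface by a small amount $s$ along
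its horizontal foliation. We show that the associated hyperbolic metric hardly
moves, unless a saddle connection of length $O(\log(1/|s|))$ becomes vertical in
the process. This exceptional event has probability $O(|s|\log^2(1/|s|))$. As a
result, a Lipschitz function on $\PM$ becomes a function on $\QM$ with almost
half a derivative in $L^2$ along circles. The second part is spectral: we show
that half a derivative is enough to obtain the full exponent $\kappa$.

The argument applies to all of $\SL(2,\R)$, and not only to the unipotent
subgroup. For the diagonal subgroup, it gives the following statement about the
flow along Thurston's stretch lines \cite{Th}.

\begin{cor}\label{cor:stretch}
The stretch flow on $\PM$ is exponentially mixing for H\"older observables, with
respect to every affine measure.
\end{cor}

\begin{rem}
The principle that nearby laminations with the same shear coordinates give nearby
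metrics goes back to Thurston \cite{Th} and Bonahon \cite{Bo}, and is central in
\cite{CF2}. Our contribution is a form of this principle in which both the error
and the measure of the exceptional set are small enough to lose only logarithms.
We do not compute $\kappa$, and we do not prove that the exponent in the Main
Theorem is optimal for the earthquake flow.
\end{rem}

\section{Statements of the results}\label{sec:statements}

We write $\norm{h}$ for the Euclidean operator norm of $h\in\SL(2,\R)$, and
\[
u_t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
n_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
a_t=\begin{pmatrix}e^{-t}&0\\0&e^{t}\end{pmatrix},\quad
r_t=\begin{pmatrix}\cos t&-\sin t\\\sin t&\cos t\end{pmatrix}.
\]

\subsection{Decay of correlations for vectors of low regularity}

We begin with the abstract result to which the problem will be reduced. By
Bargmann's classification, a non-trivial irreducible unitary representation of
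$\SL(2,\R)$ is either tempered or a member $\rho_\sigma$, $0<\sigma<1$, of the
complementary series. The parameter is normalized so that $\rho_\sigma$
approaches the trivial representation when $\sigma\to1$.

\begin{definition}
Let $\rho$ be a unitary representation of $\SL(2,\R)$ on a separable Hilbert
space, without non-zero invariant vectors. Let $\sigma(\rho)$ be the essential
supremum of the parameters of the complementary series in its decomposition into
irreducibles, with $\sigma(\rho)=0$ if $\rho$ is tempered. The \emph{exponent} of
$\rho$ is $\kappa(\rho)=1-\sigma(\rho)$. We say that $\rho$ has a \emph{spectral
gap} if $\kappa(\rho)>0$.
\end{definition}

For $0<\alpha\leq1/2$ and a vector $v$, let
\begin{equation}\label{vnorm}
|v|_\alpha=\norm{v}+\sup_{0<\theta\leq1/2}
\frac{\norm{\rho(r_\theta)v-v}}{\theta^\alpha\log(1/\theta)}.
\end{equation}

\begin{thm}\label{thm:abstract}
For every $0<\alpha\leq1/2$ there exists $C>0$ such that, for any $\rho$ as
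above, any vectors $v,w$ and any $h\in\SL(2,\R)$,
\[
|\langle\rho(h)v,w\rangle|\leq C\,|v|_\alpha|w|_\alpha\,
\norm{h}^{-2\alpha\kappa(\rho)}(1+\log\norm{h})^5 .
\]
\end{thm}

This is a variant of Ratner's estimate for H\"older vectors \cite{Rt}, in which
we keep track of the exponent. It is proved in Section \ref{sec:matrix}.

\subsection{The earthquake flow}

\subsubsection{Laminations, quadratic differentials and affine measures}

Let $\TT_g$ be the Teichm\"uller space of $S$, let $\ML$ be its space of measured
laminations, and let $\Mod$ be its mapping class group. We write $\ell_X$ for
hyperbolic length and $i$ for the intersection number. Set
\[
\PT=\{(X,\lambda)\in\TT_g\times\ML:\ell_X(\lambda)=1\},\qquad \PM=\PT/\Mod .
\]
Let $\QT$ be the space of marked holomorphic quadratic differentials of area one,
and let $\QM=\QT/\Mod$. Functions on the quotients are identified with
$\Mod$-invariant functions.

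Away from its zeros, a differential $q$ has charts $(x,y)$ in which
$q=(\mathrm{d}x+\sqrt{-1}\,\mathrm{d}y)^2$. They are unique up to translation and
sign, and $\SL(2,\R)$ acts linearly on them. The vertical foliation of $q$ has
transverse measure $|\mathrm{d}x|$, and the horizontal foliation has transverse
measure $|\mathrm{d}y|$. Note that $u_t$ preserves the first one, and $n_t$ the
second one.

\begin{thm}[Mirzakhani \cite{Mi1}, Calderon--Farre \cite{CF1}]\label{thm:conj}
There is a $\Mod$-equivariant Borel isomorphism $\Psi:\QT\to\PT$ such that
$\Psi(u_tq)=E_t\Psi(q)$. If $\Psi(q)=(X,\lambda)$, then $\lambda$ is the
lamination corresponding to the vertical foliation of $q$. The image under $\Psi$
of the Masur--Veech measure on $\QM$ is Mirzakhani's measure on $\PM$.
\end{thm}

The direction of the earthquakes is chosen so that the sign in this statement is
correct. The geometry of $\Psi$ is recalled in Section \ref{sec:model}. The
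\emph{stretch flow} is $\Psi\circ a_t\circ\Psi^{-1}$. When $\lambda$ is maximal,
which is almost surely the case for Mirzakhani's measure, it moves $X$ along the
stretch line of $\lambda$ and rescales $\lambda$ to length one.

From now on, $\mu$ is an ergodic $\SL(2,\R)$-invariant probability measure on
$\QM$, and $\nu=\Psi_*\mu$. By the theorem of Eskin and Mirzakhani \cite{EMi},
$\mu$ is algebraic, so that the following result applies to it.

\begin{thm}[\cite{AGY}, \cite{AR}, \cite{AG}]\label{thm:gap}
The representation of $\SL(2,\R)$ on the space $L^2_0(\mu)$ of functions of zero
average has a spectral gap.
\end{thm}

We denote its exponent by $\kappa\in(0,1]$.

\subsubsection{A distance on the bundle of laminations}

For $z=(X,\lambda)$ and $z'=(X',\lambda')$ in $\PT$, let
\[
d(z,z')=\sup_\gamma\,\max\left\{
\left|\log\frac{\ell_{X'}(\gamma)}{\ell_X(\gamma)}\right|,\
\left|\log\frac{\ell_{X'}(\gamma)+i(\lambda',\gamma)}
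{\ell_X(\gamma)+i(\lambda,\gamma)}\right|\right\},
\]
where $\gamma$ ranges over the essential simple closed curves. This is a
$\Mod$-invariant distance. Its first term is the length spectrum distance on
$\TT_g$. It is immediate that, for $0\leq\epsilon\leq1/4$,
\begin{equation}\label{dbound}
\left.\begin{aligned}
|\ell_{X'}(\gamma)-\ell_X(\gamma)|&\leq\epsilon\,\ell_X(\gamma)\\
|i(\lambda',\gamma)-i(\lambda,\gamma)|&\leq\epsilon\,\ell_X(\gamma)
\end{aligned}\right\}\text{ for all }\gamma
\quad\Longrightarrow\quad d(z,z')\leq4\epsilon .
\end{equation}

Let $\sys(z)=\sys(X)$ be the minimum of $1$ and of the length of the shortest
closed geodesic of $X$. The function $\log\sys$ is $1$-Lipschitz. For
$f:\PM\to\R$ and $0<\alpha\leq1$, put
\[
\norm{f}_\alpha=\sup_z|f(z)|+\sup_{z\neq z'}\frac{|f(z)-f(z')|}{d(z,z')^\alpha}.
\]
We say that $f$ is $\alpha$-H\"older (Lipschitz if $\alpha=1$) when this norm is
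finite. No condition is imposed on the support of $f$.

On a compact set, finitely many functions $\ell_\cdot(\gamma)$ give a smooth
embedding of $\TT_g$, and finitely many functions $i(\cdot,\gamma)$ give a
piecewise linear embedding of $\ML$ (see \cite{FLP}, \cite{Ke}). Therefore, a
compactly supported function which is $\alpha$-H\"older in Fenchel--Nielsen and
train track coordinates is $\alpha$-H\"older in our sense.

\subsubsection{Polynomial decay of correlations}

Since $\norm{f}_{1/2}\leq3\norm{f}_\alpha$ for $\alpha\geq1/2$, the case
$\alpha=1/2$ of the next theorem covers Lipschitz observables.

\begin{thm}\label{thm:decay}
Let $0<\alpha\leq1/2$. There exists $C>0$, depending on $\mu$ and $\alpha$, such
that for all $\alpha$-H\"older functions $f_1,f_2$ on $\PM$ and all $t\geq2$,
\[
\left|\int f_1\cdot f_2\circ E_t\dd\nu-\int f_1\dd\nu\int f_2\dd\nu\right|
\leq C\norm{f_1}_\alpha\norm{f_2}_\alpha\,t^{-2\alpha\kappa}(\log t)^5 .
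\]
For the stretch flow, the same holds with $t^{-2\alpha\kappa}(\log t)^5$ replaced
by $e^{-2\alpha\kappa t}t^5$.
\end{thm}

The main step is an estimate on the isomorphism $\Psi$ itself. For
$h\in\SL(2,\R)$, let
\[
\omega(h)=\int_{\QM}\min\{1,d(\Psi(hq),\Psi(q))\}\dd\mu(q).
\]
The integrand is defined on $\QT$ and is $\Mod$-invariant, so this makes sense.

\begin{thm}\label{thm:regularity}
There exists $C>0$, depending on $\mu$, such that for $0<|s|\leq1/2$,
\[
\omega(u_s)+\omega(n_s)+\omega(r_s)\leq C|s|\log^2(1/|s|).
\]
\end{thm}

We mention three consequences of Theorem \ref{thm:decay}. The first one concerns
individual earthquake paths.

\begin{cor}\label{cor:birkhoff}
Let $f$ be Lipschitz and let $\epsilon>0$. For $\nu$-almost every $z$,
\[
\frac1T\int_0^Tf(E_tz)\dd t=\int f\dd\nu+O\bigl(T^{-\kappa/2+\epsilon}\bigr).
\]
\end{cor}

The second one allows unbounded observables, in classes modelled on those of
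\cite{AGY}. For $k\geq0$, let
\[
\norm{f}_{k,\alpha}=\sup_z\,\sys(z)^k|f(z)|
+\sup_{0<d(z,z')\leq1}\sys(z)^k\frac{|f(z)-f(z')|}{d(z,z')^\alpha}.
\]

\begin{cor}\label{cor:unbounded}
Let $k\geq0$, $0<\alpha\leq1/2$ and $p>2$. There exist $C,\delta>0$ such that,
for all $t\geq2$,
\[
|C_t(f_1,f_2)|\leq Ct^{-\delta}
\prod_{j=1,2}\bigl(\norm{f_j}_{k,\alpha}+\norm{f_j}_{L^p(\nu)}\bigr).
\]
\end{cor}

The third one is a statement about $\MM_g$. Let $B(X)$ be the Thurston measure of
$\{\lambda:\ell_X(\lambda)\leq1\}$, and let $b_g=\int_{\MM_g}B\dd\WP$.
Mirzakhani's measure projects to $b_g^{-1}B\dd\WP$. Its conditional measure $m_X$
above $X$ is the normalized cone measure defined by Thurston's measure on the
unit sphere of $\ell_X$.

\begin{cor}\label{cor:wp}
Let $\psi$ and $f$ be Lipschitz functions on $\MM_g$, with
$\int\psi\dd\WP=1$. Then, with $\kappa$ the exponent of the Masur--Veech measure,
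\[
\int_{\MM_g}\int f(E_{t\lambda}X)\dd m_X(\lambda)\,\psi(X)\dd\WP(X)
=\frac1{b_g}\int_{\MM_g}fB\dd\WP+O\bigl(t^{-\kappa}(\log t)^5\bigr).
\]
\end{cor}

\section{The flat model}\label{sec:model}

In this section we describe $\Psi$ on a set of full measure, and we estimate the
measure of the thin part. Constants in geometric statements depend only on $g$.
Constants in statements about measures may also depend on $\mu$.

\subsection{The horocyclic foliation}

Say that $q$ is \emph{generic} if it has no vertical and no horizontal saddle
connection. Both foliations of $q$ are then minimal. For generic $q$, the pair
$(X,\lambda)=\Psi(q)$ has the following description. It is due to Thurston
\cite{Th}, Bonahon \cite{Bo} and Mirzakhani \cite{Mi1} when the zeros are simple,
and to Calderon and Farre \cite{CF1} in general.\footnote{Calderon and Farre use
the orthogeodesic foliation. In a regular ideal polygon, it joins the same pairs
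of boundary points as the horocyclic foliation, so the two define the same
measured foliation. They also exchange the roles of horizontal and vertical.}

\begin{enumerate}
\item[(P1)] The components of $X\setminus\lambda$ are regular ideal polygons.
There is one polygon with $m$ sides for each zero of $q$ of cone angle $m\pi$. In
such a polygon, the horocyclic arcs centered at the vertices and joining the
midpoints of consecutive sides bound a compact \emph{central region}. The rest of
the polygon consists of $m$ \emph{spikes}, each foliated by horocyclic arcs. The
arc at distance $y$ from the central region is said to have \emph{depth} $y$. Its
length is at most $2e^{-y}$.

\item[(P2)] These arcs extend to a foliation $F$ of the complement of the central
regions, orthogonal to $\lambda$. Its transverse measure is given by arc length
along the leaves of $\lambda$, and the transverse measure of any path is at most
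its length. Each leaf of $F$ meets $\lambda$ in a set of zero length (see also
\cite{BS}).

\item[(P3)] There is a continuous surjection $\Pi$ from $X$ to the flat surface
$(S,q)$, compatible with markings and orientations. It sends $F$, with its
transverse measure, to the horizontal foliation, and it sends the leaves of
$\lambda$ isometrically to vertical lines. It collapses each central region to a
zero, and each spike to a vertical separatrix, the arc of depth $y$ going to the
point at distance $y$ from the zero. All the other fibers of $\Pi$ are points.
\end{enumerate}
The number of spikes is at most $12g-12$, and the central regions have bounded
diameter. By (P2), every closed curve $\gamma$ satisfies
\begin{equation}\label{Flength}
i(F,\gamma)\leq\ell_X(\gamma).
\end{equation}

\subsection{Saddle connections}

A saddle connection has a holonomy vector $(x,y)$, defined up to sign. Every
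essential simple closed curve $\gamma$ has a flat geodesic representative made of
saddle connections. If $(x_j,y_j)$ are their holonomies, then
\begin{equation}\label{flatgeod}
i(\lambda,\gamma)=\sum_j|x_j|,\qquad i(F,\gamma)=\sum_j|y_j|.
\end{equation}
This representative remains geodesic under the action of $\SL(2,\R)$. Hence, if
$q$ is generic and $\Psi(n_sq)=(X',\lambda')$, we have
\begin{equation}\label{lambdamove}
|i(\lambda',\gamma)-i(\lambda,\gamma)|\leq|s|\,i(F,\gamma)\leq|s|\,\ell_X(\gamma).
\end{equation}

The Siegel--Veech formula (\cite{Ve}, \cite{EM}), applied to the orientation
covers, states that the $\mu$-average of the number of saddle connections with
holonomy in a Borel set $W\subset\R^2$ is a finite constant times $\Leb(W)$. In
particular,
\begin{equation}\label{SV}
\mu\{q:q\text{ has a saddle connection with holonomy in }W\}\leq C\,\Leb(W).
\end{equation}
Taking for $W$ the union of the two axes, we see that $\mu$-almost every $q$ is
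generic.

\subsection{Short geodesics}

We write $\widetilde X$ for the universal cover of $X$, and $\dist$ for the
hyperbolic distance.

\begin{lem}\label{lem:orbit}
For every $R>0$ there exists $C>0$ such that a ball of radius $R$ in
$\widetilde X$ contains at most $C/\sys(X)$ points of any orbit of $\pi_1(X)$.
\end{lem}

\begin{proof}
Let $\epsilon_0$ be a Margulis constant. The points of an orbit lying in a set of
diameter less than $\epsilon_0$ belong to a single orbit of a cyclic group. A
generator of this group has translation length at least $\sys(X)$, so there are
at most $1+\epsilon_0/\sys(X)$ such points. A ball of radius $R$ is covered by
boundedly many sets of this diameter.
\end{proof}

\begin{lem}\label{lem:intersection}
Let $(X,\lambda)\in\PT$ and let $\gamma$ be a simple closed geodesic. Then
$i(\lambda,\gamma)\leq C\ell_X(\gamma)/\sys(X)$. If $\ell_X(\gamma)\leq1$, then
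moreover $i(\lambda,\gamma)\leq C$.
\end{lem}

\begin{proof}
Suppose that $\ell_X(\gamma)\leq1$. By the collar lemma, $\gamma$ has an embedded
collar of definite width, and a leaf which crosses $\gamma$ crosses the whole
collar. Since $\ell_X(\lambda)=1$, we get $i(\lambda,\gamma)\leq C$. The first
inequality follows in this case, because $\ell_X(\gamma)\geq\sys(X)$.

Suppose now that $\ell_X(\gamma)>1$, and cut $\gamma$ into at most
$2\ell_X(\gamma)$ arcs of length at most $1$. Lift one of them to $\widetilde X$,
and consider the ball of radius $2$ around one of its endpoints. A leaf of
$\widetilde\lambda$ crosses the arc at most once, and if it does, it has length
at least $2$ inside the ball. By Lemma \ref{lem:orbit}, the total length of
$\widetilde\lambda$ in the ball is at most $C\ell_X(\lambda)/\sys(X)$. So each
arc has transverse measure at most $C/\sys(X)$.
\end{proof}

\begin{prop}\label{prop:thin}
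There exists $C>0$ such that $\nu\{\sys<\eta\}\leq C\eta$ for all $\eta>0$.
\end{prop}

\begin{proof}
We may assume that $\eta\leq1$. Let $q$ be generic, and suppose that
$\Psi(q)=(X,\lambda)$ has a closed geodesic of length less than $\eta$. The
shortest one, $\gamma$, is simple. We have $i(\lambda,\gamma)\leq C$ by Lemma
\ref{lem:intersection}, and $i(F,\gamma)\leq\eta$ by \eqref{Flength}. By
\eqref{flatgeod}, $q$ has a saddle connection with holonomy in
$[-C,C]\times[-\eta,\eta]$. The result follows from \eqref{SV}.
\end{proof}

\section{Reduction to the regularity estimate}

Here we assume Theorems \ref{thm:abstract} and \ref{thm:regularity}, and we
derive the other results.

\subsection{Decay of correlations}

\begin{proof}[Proof of Theorem \ref{thm:decay} and Corollary \ref{cor:stretch}]
Let $\rho$ be the representation on $L^2_0(\mu)$, given by
$\rho(h)v(q)=v(h^{-1}q)$. For an $\alpha$-H\"older function $f$, set
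$v_f=f\circ\Psi-\int f\dd\nu$. We have
\[
|f(z)-f(z')|\leq2\norm{f}_\alpha\min\{1,d(z,z')\}^\alpha .
\]
Since $2\alpha\leq1$, Jensen's inequality and Theorem \ref{thm:regularity} give,
for $0<\theta\leq1/2$,
\[
\norm{\rho(r_\theta)v_f-v_f}_{L^2}^2
\leq4\norm{f}_\alpha^2\,\omega(r_{-\theta})^{2\alpha}
\leq C\norm{f}_\alpha^2\,\theta^{2\alpha}\log^2(1/\theta).
\]
Thus $|v_f|_\alpha\leq C\norm{f}_\alpha$. By Theorem \ref{thm:conj},
\[
C_t(f_1,f_2)=\langle\rho(u_t)v_{f_1},v_{f_2}\rangle .
\]
As $t\leq\norm{u_t}\leq t+1$, Theorem \ref{thm:abstract} gives the required
bound, and $\kappa>0$ by Theorem \ref{thm:gap}. For the stretch flow, replace
$u_t$ by $a_t$, whose norm is $e^t$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:birkhoff}]
We use the dyadic argument of G\'al and Koksma. Assume that $\int f\dd\nu=0$, and
put $b=2-\kappa+\epsilon>1$. For an interval $I$ of length at least $1$, let
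$S_I=\int_If\circ E_t\dd t$. Theorem \ref{thm:decay} gives
$\norm{S_I}_{L^2}^2\leq C|I|^b$.

For an integer $T\leq2^n$, the interval $[0,T]$ is a union of at most $n+1$
dyadic intervals of length at least $1$. Hence
\[
\int\max_{T\leq2^n}S_{[0,T]}^2\dd\nu
\leq(n+1)\sum_{j=0}^n2^{n-j}\,C\,2^{jb}\leq C(n+1)^2\,2^{nb}.
\]
By the Borel--Cantelli lemma, $S_{[0,T]}=O(T^{(b+\epsilon)/2})$ almost surely.
Since $f$ is bounded, this extends to real values of $T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unbounded}]
Normalize $f_1$ and $f_2$ so that both factors in the product are equal to $1$.
For $0<\eta\leq1$, let $\chi=\min\{1,\max\{0,\log(\sys/\eta)\}\}$. This function
is $1$-Lipschitz, vanishes on $\{\sys\leq\eta\}$, and equals $1$ on
$\{\sys\geq e\eta\}$. So $\norm{\chi f_j}_\alpha\leq C\eta^{-k}$. By H\"older's
inequality and Proposition \ref{prop:thin},
$\norm{(1-\chi)f_j}_{L^2}\leq C\eta^{1/2-1/p}$. Theorem \ref{thm:decay} then
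yields
\[
|C_t(f_1,f_2)|\leq C\eta^{-2k}t^{-\alpha\kappa}+C\eta^{1/2-1/p}.
\]
It remains to choose $\eta=t^{-\alpha\kappa/(2k+1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wp}]
The integral on the left is $\int(b_g\psi/B)\cdot f\circ E_t\dd\nu$, and
$b_g\psi/B$ has $\nu$-average $1$. Weighted simple closed curves are dense in
$\ML$, and Thurston's measure is homogeneous of degree $6g-6$. Hence $\log B$ is
$(6g-6)$-Lipschitz for the length spectrum distance. Moreover, $B$ is positive,
continuous and proper \cite{Mi2}, so it is bounded from below. Therefore
$\psi/B$ is bounded and Lipschitz, and Theorem \ref{thm:decay} applies.
\end{proof}

\section{A stability estimate}\label{sec:stability}

The shear $n_s$ keeps the horizontal foliation and changes the lamination. We
show that it has almost no effect on the hyperbolic metric, as long as no short
saddle connection passes through the vertical direction. For $D\geq1$, let
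\[
W(s,D)=\{(x,y)\in\R^2:|y|\leq2D,\ |x|\leq|s|\,|y|\}.
\]
This set has area $8|s|D^2$.

\begin{thm}\label{thm:stability}
There exist constants $C_1,C_2\geq1$, depending only on $g$, with the following
property. Let $D\geq1$ be an integer, let $C_1e^{-D}<\eta\leq1$, and let
$s\in\R$. Consider $q\in\QT$ and $q'=n_sq$, and write $\Psi(q)=(X,\lambda)$ and
$\Psi(q')=(X',\lambda')$. Assume that
\begin{enumerate}
\item $q$ and $q'$ are generic,
\item $q$ has no saddle connection with holonomy in $W(s,D)$,
\item $\sys(X)\geq\eta$ and $\sys(X')\geq\eta$.
\end{enumerate}
Then every essential closed curve $\gamma$ satisfies
\[
|\ell_{X'}(\gamma)-\ell_X(\gamma)|\leq C_2\,De^{-D}\eta^{-3}\,\ell_X(\gamma).
\]
\end{thm}

The proof occupies the rest of this section. We will see that $X$ and $X'$ are
assembled from the same truncated polygons, joined in the same pattern across
very thin strips.

\subsection{Moving the separatrices}

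We regard all the differentials $n_\tau q$ as flat structures on one surface $S$,
with the same zeros. They have the same horizontal measured foliation. Let
$\Sigma_\tau$ be the union of the initial segments of length $D$ of all the
vertical separatrices of $n_\tau q$. The \emph{depth} of a point of $\Sigma_\tau$
is its distance to the zero along its segment. The points of depth $D$ are the
\emph{tips}.

\begin{lem}\label{lem:isotopy}
For $\tau$ between $0$ and $s$, the set $\Sigma_\tau$ is a disjoint union of
embedded stars, one for each zero. There is a homeomorphism $\varphi$ of $S$,
isotopic to the identity, which fixes the zeros, preserves each horizontal leaf
and the transverse measure, and sends $\Sigma_0$ onto $\Sigma_s$ without changing
depths.
\end{lem}

\begin{proof}
If a segment of $\Sigma_\tau$ ran into a zero, or met another segment away from
the zeros, then $n_\tau q$ would have a vertical saddle connection of length at
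most $2D$. Its holonomy for $q$ would be $(-\tau y,y)$ with $|y|\leq2D$. This is
excluded by assumption (2), which proves the first claim.

Fix $\tau_0$ between $0$ and $s$. Choose disjoint disc neighborhoods of the stars
of $\Sigma_{\tau_0}$. In each of them, the flat coordinates $(x,y)$ of $q$
centered at the zero are locally defined up to a common sign. Thus the horizontal
vector field $-y\,\partial_x$ is well defined, and its flow is a linear shear in
these coordinates. The segments of $\Sigma_\tau$ consist of points $(-\tau y,y)$
with $|y|\leq D$. So, for $\tau$ close to $\tau_0$, the flow at time
$\tau-\tau_0$ sends $\Sigma_{\tau_0}$ to $\Sigma_\tau$ and preserves depths.

Multiply the vector field by a cutoff function equal to $1$ near the stars and
supported in the discs. We obtain a flow on $S$ which moves points along
horizontal leaves, fixes the zeros, and has the same effect on $\Sigma_{\tau_0}$
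for small times. By compactness of the interval between $0$ and $s$, finitely
many maps of this form can be composed to give $\varphi$.
\end{proof}

\subsection{Truncated polygons and ties}

A \emph{side} of a star of $\Sigma_0$ is the union of two consecutive segments,
seen from the sector of angle $\pi$ between them. It is a vertical segment of
length $2D$. Since $q$ is generic, every horizontal half-leaf meets $\Sigma_0$.
From each tip, draw the two horizontal segments which end at their first return
to $\Sigma_0$. Cutting $S$ along $\Sigma_0$ and along these segments, we obtain
finitely many flat rectangles, as in the zippered rectangle construction. Each
vertical side of a rectangle lies in a side of a star.

We now pull this decomposition back to $X$ by $\Pi$. By (P3), the preimage of a
star is a closed \emph{truncated polygon}, made of the central region of an ideal
polygon and of the parts of its spikes of depth at most $D$. If the polygon has
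$m$ sides, the truncated polygon is bounded by $m$ geodesic sides of length $2D$
and by $m$ horocyclic arcs. The geodesic sides correspond isometrically to the
sides of the star, and the horocyclic arcs correspond to its tips.

Each flat rectangle gives a rectangle in $X$, foliated by arcs of $F$. Its two
vertical sides lie in geodesic sides of truncated polygons. The arcs of $F$ which
cross the interior of a rectangle, from one vertical side to the other, will be
called \emph{ties}; they include their endpoints. The same construction, applied
to $q'$, $\Sigma_s$ and the collapsing map $\Pi'$ of $X'$, defines truncated
polygons and ties in $X'$.

\begin{lem}\label{lem:map}
There is a homeomorphism $\Phi:X\to X'$, compatible with the markings, which maps
each truncated polygon isometrically onto a truncated polygon, and each tie onto
a tie.
\end{lem}

\begin{proof}
As a foliated surface, $X$ is obtained by slitting $S$ along $\Sigma_0$ and
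inserting a truncated polygon in each slit star. The incidences between polygons
and rectangles, and the heights at which they are attached to each other, are
determined by $\Sigma_0$ and the horizontal measured foliation. By Lemma
\ref{lem:isotopy}, $\varphi$ carries these data to the corresponding data for
$X'$. It thus induces a correspondence between the two decompositions.

Corresponding truncated polygons come from regular ideal polygons with the same
number of sides, cut at the same depth $D$. On each of them, let $\Phi$ be the
orientation preserving isometry which matches the spikes in the way that
$\varphi$ matches the separatrices. Since $\varphi$ preserves depths and
horizontal leaves, $\Phi$ sends the two endpoints of a tie of $X$ to the two
endpoints of a tie in the corresponding rectangle of $X'$.

On each horizontal edge of the decomposition which is not in a truncated polygon,
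extend $\Phi$ by any homeomorphism onto the corresponding edge with the
prescribed values at the endpoints. Now $\Phi$ is defined on the boundary of
every rectangle. Identify two corresponding rectangles with $[0,1]\times[0,H]$,
the second coordinate being the height. On the bottom and on the top, $\Phi$ is
given by two increasing homeomorphisms of $[0,1]$. Interpolating linearly between
them, we extend $\Phi$ to a homeomorphism of the rectangle which preserves the
height. It sends ties to ties.

Finally, $\Pi'\circ\Phi$ and $\varphi\circ\Pi$ send each cell of the
decomposition into the same star, edge or rectangle, so they are homotopic. As
$\varphi$ is isotopic to the identity, $\Phi$ is compatible with the markings.
\end{proof}

\begin{lem}\label{lem:ties}
If $C_1$ is large enough in terms of $g$, all the ties of $X$ and of $X'$ have
length at most $\delta:=C_1e^{-D}/\eta<1$.
\end{lem}

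\begin{proof}
The argument is the same for both surfaces. Lift a tie to $\widetilde X$, and let
$J$ be a subarc of length at most $1$. By (P2), up to a set of zero length, $J$
is contained in spikes, where it runs along horocyclic arcs of depth greater than
$D$. It crosses each spike of $\widetilde X$ at most once. Indeed, in the
universal cover of the flat surface, which is nonpositively curved, a horizontal
leaf and a vertical separatrix meet at most once.

Let $k\geq D$ be an integer. The part of a spike between the depths $k$ and $k+1$
has diameter at most $3$, and there are at most $12g-12$ such parts in $X$. By
Lemma \ref{lem:orbit}, at most $C/\eta$ of their lifts meet $J$. By (P1), each of
these contributes at most $2e^{-k}$ to the length of $J$. Hence the length of $J$
is at most
\[
\frac C\eta\sum_{k\geq D}2e^{-k}\leq\frac{C_1e^{-D}}{\eta}=\delta
\]
for a suitable $C_1$. Since $\delta<1$, the tie has no subarc of length $1$. We
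can therefore take for $J$ the whole tie.
\end{proof}

\subsection{Comparison of lengths}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Lift $\Phi$ to an equivariant homeomorphism $\widetilde X\to\widetilde X'$, still
denoted by $\Phi$. On each lifted truncated polygon, it agrees with an isometry
from $\widetilde X$ to $\widetilde X'$.

Cut each truncated polygon into its central region and the parts of its spikes
between consecutive integer depths. This gives at most $CD$ closed pieces in $X$,
of bounded diameter. For each lift $A$ of a piece, let $\widehat A$ be the
closure of the union of $A$ and of all the lifted ties having an endpoint in $A$.
The closed sets $\widehat A$ cover $\widetilde X$, and by Lemma \ref{lem:ties}
they have bounded diameter. By Lemma \ref{lem:orbit}, a geodesic segment of
length at most $1$ meets at most $N=CD/\eta$ of them.

We claim that
\begin{equation}\label{cell}
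\dist(\Phi a,\Phi b)\leq\dist(a,b)+4\delta\qquad\text{for all }a,b\in\widehat A.
\end{equation}
By continuity, it suffices to treat points which lie in $A$ or on a tie ending in
$A$. If $a\in A$, put $a_0=a$. Otherwise, let $a_0$ be an endpoint in $A$ of the
tie through $a$. By Lemmas \ref{lem:map} and \ref{lem:ties},
$\dist(a,a_0)\leq\delta$ and $\dist(\Phi a,\Phi a_0)\leq\delta$. Define $b_0$ in
the same way. Since $\dist(\Phi a_0,\Phi b_0)=\dist(a_0,b_0)$, the claim follows
from the triangle inequality.

Consider now a geodesic segment $[a,b]$ of length at most $1$, and set $p_0=a$.
Suppose that $p_j\in[a,b)$ has been defined. Finitely many of the closed sets
$\widehat A$ cover the segment, so one of them contains $p_j$ and some later
point of the segment. Let $p_{j+1}$ be the last point of $[a,b]$ in this set. No
set can be used twice, so we reach $b$ in at most $N$ steps. The points $p_j$ lie
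in order on a geodesic, and summing \eqref{cell} gives
\begin{equation}\label{unit}
\dist(\Phi a,\Phi b)\leq\dist(a,b)+4N\delta .
\end{equation}

Let $\gamma$ be a closed geodesic of $X$, of length $\ell\geq\eta$. Cut one
period of a lift of $\gamma$ into at most $\ell+1$ segments of length at most
$1$, and apply \eqref{unit} to each of them. The images of the two ends of the
period differ by the deck transformation of $\widetilde X'$ corresponding to
$\gamma$. Hence
\[
\ell_{X'}(\gamma)\leq\ell+4N\delta(\ell+1)
\leq\Bigl(1+\frac{8N\delta}{\eta}\Bigr)\ell
\leq\bigl(1+C_2De^{-D}\eta^{-3}\bigr)\ell_X(\gamma).
\]
The same argument applies to $\Phi^{-1}$, and gives this inequality with $X$ and
$X'$ exchanged. The two inequalities imply the theorem.
\end{proof}

\section{Proof of the regularity estimate}

We prove Theorem \ref{thm:regularity} by treating the three subgroups in turn.
Since $\omega\leq1$, we may assume that $|s|$ is small.

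\begin{lem}\label{lem:n}
We have $\omega(n_s)\leq C|s|\log^2(1/|s|)$.
\end{lem}

\begin{proof}
Take $\eta=|s|$ and $D=\lceil5\log(1/|s|)\rceil$. For small $|s|$, we have
$C_1e^{-D}<\eta$ and $C_2De^{-D}\eta^{-3}\leq|s|\leq1/4$. Let $G$ be the set of
$q$ which satisfy the three assumptions of Theorem \ref{thm:stability}. For
$q\in G$, that theorem, together with \eqref{lambdamove} and \eqref{dbound},
gives
\[
d(\Psi(n_sq),\Psi(q))\leq4|s|.
\]

Recall that $\mu$ is invariant under $n_s$. Assumption (1) holds almost
everywhere. By \eqref{SV}, assumption (2) fails on a set of measure at most
$C|s|D^2$. By Proposition \ref{prop:thin}, assumption (3) fails on a set of
measure at most $C|s|$. Therefore
$\omega(n_s)\leq4|s|+\mu(\QM\setminus G)\leq C|s|\log^2(1/|s|)$.
\end{proof}

\begin{lem}\label{lem:u}
We have $\omega(u_s)\leq C|s|\log(1/|s|)$.
\end{lem}

\begin{proof}
Let $z=(X,\lambda)$. By Kerckhoff's formula for the derivative of length along an
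earthquake \cite{Ke}, and by Lemma \ref{lem:intersection},
\[
|\ell_{E_{s\lambda}X}(\gamma)-\ell_X(\gamma)|\leq|s|\,i(\lambda,\gamma)
\leq\frac{C|s|}{\sys(X)}\,\ell_X(\gamma)
\]
for every simple closed curve $\gamma$. The lamination does not change, so
\eqref{dbound} gives $\min\{1,d(E_sz,z)\}\leq C\min\{1,|s|/\sys(z)\}$. Using
Proposition \ref{prop:thin}, we obtain
\[
\omega(u_s)\leq C\int_0^1\nu\{\sys<|s|/y\}\dd y
\leq C\int_0^1\min\{1,|s|/y\}\dd y\leq C|s|\log(1/|s|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regularity}]
The triangle inequality and the invariance of $\mu$ give
$\omega(h_1h_2)\leq\omega(h_1)+\omega(h_2)$. A rotation is a product of three
shears:
\[
r_s=u_{\tan(s/2)}\;n_{-\sin s}\;u_{\tan(s/2)} .
\]
The three parameters have absolute value between $|s|/2$ and $|s|$. The bound for
$\omega(r_s)$ thus follows from Lemmas \ref{lem:n} and \ref{lem:u}.
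\end{proof}

\section{Decay of matrix coefficients}\label{sec:matrix}

In this section we prove Theorem \ref{thm:abstract}. We write
$\kappa=\kappa(\rho)$ and $L=1+\log\norm{h}$. A vector $v$ has \emph{weight}
$n\in\Z$ if $\rho(r_\theta)v=e^{\sqrt{-1}\,n\theta}v$ for all $\theta$.

\subsection{Vectors of pure weight}

We need a bound which does not depend on the weights. Such bounds are classical.
We include the short argument for the complementary series, since this uniformity
is what gives the exponent.

\begin{lem}\label{lem:weights}
There is an absolute constant $C$ such that any two vectors $v,w$ of pure weights
satisfy
\[
|\langle\rho(h)v,w\rangle|\leq CL\norm{h}^{-\kappa}\norm{v}\norm{w}.
\]
\end{lem}

\begin{proof}
Decompose $\rho$ as a direct integral of irreducible representations. The
components of $v$ and $w$ have the same weights as $v$ and $w$. By the
Cauchy--Schwarz inequality, it is enough to prove the bound for a tempered
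representation, and for $\rho_\sigma$ with $\sigma\leq1-\kappa$.

Let $\xi_\theta=(\cos\theta,\sin\theta)$ and, for $0\leq\sigma<1$,
\[
\phi_\sigma(h)=\frac1{2\pi}\int_0^{2\pi}\norm{h^{-1}\xi_\theta}^{-1-\sigma}\dd\theta .
\]
This quantity depends only on $\norm{h}=\norm{h^{-1}}$. The function $\phi_0$ is
the Harish-Chandra function, and it satisfies $\phi_0(h)\leq CL\norm{h}^{-1}$.
Since $\norm{h^{-1}\xi_\theta}\geq\norm{h}^{-1}$, we get
\begin{equation}\label{spherical}
\phi_\sigma(h)\leq\norm{h}^\sigma\phi_0(h)\leq CL\norm{h}^{-(1-\sigma)}.
\end{equation}

For a tempered representation, the theorem of Cowling, Haagerup and Howe
\cite[Theorem 2]{CHH} bounds $|\langle\rho(h)v,w\rangle|$ by
$\phi_0(h)\norm{v}\norm{w}$ times the square root of the product of the
dimensions of the spaces spanned by the $\SO(2,\R)$-orbits of $v$ and $w$. Here
both dimensions are one, and the bound follows since $\kappa\leq1$.

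The representation $\rho_\sigma$ is realized on even functions on
$\R^2\setminus\{0\}$ which are homogeneous of degree $-1-\sigma$, with
$\rho_\sigma(h)e(\xi)=e(h^{-1}\xi)$. Its vectors of pure weight are the multiples
of the functions $e_n$, $n\in2\Z$, defined by
$e_n(\xi_\theta)=e^{-\sqrt{-1}\,n\theta}$. They are orthogonal for the invariant
scalar product; let $c_n=\langle e_n,e_n\rangle>0$. The number
$\langle\rho_\sigma(h)e_n,e_m\rangle$ is $c_m$ times a Fourier coefficient of the
restriction of $\rho_\sigma(h)e_n$ to the unit circle. This restriction has
modulus $\norm{h^{-1}\xi_\theta}^{-1-\sigma}$, so
\[
|\langle\rho_\sigma(h)e_n,e_m\rangle|\leq c_m\,\phi_\sigma(h).
\]
By unitarity, the left side equals $|\langle\rho_\sigma(h^{-1})e_m,e_n\rangle|$,
so it is also at most $c_n\phi_\sigma(h)$. Taking the geometric mean, we bound it
by $\phi_\sigma(h)\norm{e_n}\norm{e_m}$. We conclude with \eqref{spherical}.
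\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}}

Assume that $|v|_\alpha=|w|_\alpha=1$. Let $v_0$ be the component of $v$ of
weight $0$. For $j\geq1$, let $v_j$ be the sum of the components of $v$ whose
weight satisfies $2^{j-1}\leq|n|<2^j$. For these weights and for $\theta=2^{-j}$,
the number $|e^{\sqrt{-1}\,n\theta}-1|$ is bounded from below by an absolute
constant. So $\norm{v_j}\leq C\norm{\rho(r_\theta)v-v}$, and \eqref{vnorm} gives
\[
\norm{v_j}\leq C(j+1)2^{-\alpha j}\qquad(j\geq0).
\]
Define $w_k$ in the same way.

The vector $v_j$ is a sum of at most $2^j$ orthogonal vectors of pure weight, so
the sum of their norms is at most $2^{j/2}\norm{v_j}$. Combining Lemma
\ref{lem:weights} with the trivial bound, we get
\[
|\langle\rho(h)v_j,w_k\rangle|\leq
C\min\bigl\{1,\,2^{(j+k)/2}L\norm{h}^{-\kappa}\bigr\}\norm{v_j}\norm{w_k}.
\]
Grouping the terms according to $m=j+k$, we find
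\[
|\langle\rho(h)v,w\rangle|\leq
C\sum_{m\geq0}(m+1)^3\,2^{-\alpha m}
\min\bigl\{1,\,2^{m/2}L\norm{h}^{-\kappa}\bigr\}.
\]

Let $m_0=2\kappa\log_2\norm{h}$, so that $m_0+1\leq CL$. Since $\alpha\leq1/2$,
the terms with $m\leq m_0$ contribute at most
\[
C(m_0+1)^4\,2^{(1/2-\alpha)m_0}L\norm{h}^{-\kappa}
\leq CL^5\norm{h}^{-2\alpha\kappa}.
\]
The terms with $m>m_0$ contribute at most
$C(m_0+1)^3\,2^{-\alpha m_0}\leq CL^3\norm{h}^{-2\alpha\kappa}$, with a constant
depending on $\alpha$. This proves Theorem \ref{thm:abstract}, and with it the
Main Theorem. \qed

\begin{thebibliography}{CHH}

\bibitem[AG]{AG} Avila, A.; Gou\"ezel, S.
Small eigenvalues of the Laplacian for algebraic measures in moduli space, and
mixing properties of the Teichm\"uller flow.
Ann. of Math. (2) 178 (2013), 385--442.

\bibitem[AGY]{AGY} Avila, A.; Gou\"ezel, S.; Yoccoz, J.-C.
Exponential mixing for the Teichm\"uller flow.
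Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 143--211.

\bibitem[AR]{AR} Avila, A.; Resende, M. J.
Exponential mixing for the Teichm\"uller flow in the space of quadratic
differentials. Comment. Math. Helv. 87 (2012), 589--638.

\bibitem[AW]{AW} Arana-Herrera, F.; Wright, A.
The asymmetry of Thurston's earthquake flow. Geom. Topol. 28 (2024).

\bibitem[Bf]{Bf} Bonnafoux, E.
Upper bound on the rate of mixing for the earthquake flow on moduli spaces.
Preprint (2022).

\bibitem[Bo]{Bo} Bonahon, F.
Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic
form. Ann. Fac. Sci. Toulouse Math. (6) 5 (1996), 233--297.

\bibitem[BS]{BS} Birman, J.; Series, C.
Geodesics with bounded intersection number on surfaces are sparsely distributed.
Topology 24 (1985), 217--225.

\bibitem[CF1]{CF1} Calderon, A.; Farre, J.
Shear-shape cocycles for measured laminations and ergodic theory of the
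earthquake flow. Geom. Topol. 28 (2024).

\bibitem[CF2]{CF2} Calderon, A.; Farre, J.
Continuity of the orthogeodesic foliation and ergodic theory of the earthquake
flow. Preprint (2024).

\bibitem[CHH]{CHH} Cowling, M.; Haagerup, U.; Howe, R.
Almost $L^2$ matrix coefficients. J. Reine Angew. Math. 387 (1988), 97--110.

\bibitem[EM]{EM} Eskin, A.; Masur, H.
Asymptotic formulas on flat surfaces.
Ergodic Theory Dynam. Systems 21 (2001), 443--478.

\bibitem[EMi]{EMi} Eskin, A.; Mirzakhani, M.
Invariant and stationary measures for the $\SL(2,\R)$ action on moduli space.
Publ. Math. Inst. Hautes \'Etudes Sci. 127 (2018), 95--324.

\bibitem[FLP]{FLP} Fathi, A.; Laudenbach, F.; Po\'enaru, V.
Travaux de Thurston sur les surfaces. Ast\'erisque 66--67 (1979).

\bibitem[Ke]{Ke} Kerckhoff, S.
The Nielsen realization problem. Ann. of Math. (2) 117 (1983), 235--265.

\bibitem[Mi1]{Mi1} Mirzakhani, M.
Ergodic theory of the earthquake flow.
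Int. Math. Res. Not. (2008), Art. ID rnm116.

\bibitem[Mi2]{Mi2} Mirzakhani, M.
Growth of the number of simple closed geodesics on hyperbolic surfaces.
Ann. of Math. (2) 168 (2008), 97--125.

\bibitem[Rt]{Rt} Ratner, M.
The rate of mixing for geodesic and horocycle flows.
Ergodic Theory Dynam. Systems 7 (1987), 267--288.

\bibitem[Th]{Th} Thurston, W.
Minimal stretch maps between hyperbolic surfaces.
Preprint (1986), arXiv:math/9801039.

\bibitem[Ve]{Ve} Veech, W.
Siegel measures. Ann. of Math. (2) 148 (1998), 895--944.

\end{thebibliography}

\end{document}
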